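\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bH}{\mathbb H}
\newcommand{\bL}{\mathbb L}
\newcommand{\gm}{\mathbf{G_m}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\dg}{\check{\mathfrak g}}
\newcommand{\dt}{\check{\mathfrak t}}
\newcommand{\D}{\mathrm D}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\Sph}{\mathrm{Sph}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
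\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\MHM}{MHM}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bim}{Bim}
\DeclareMathOperator{\RMod}{RMod}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Lie}{Lie}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title[Derived Satake equivalence for Hodge modules and motives]{Derived Satake equivalence for Hodge modules and motives on affine Grassmannians}
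\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a reductive group. We describe the $G_\cO$-equivariant derived category of mixed Hodge modules on the affine Grassmannian, with its convolution product and with or without loop rotation, in terms of the Langlands dual Lie algebra. The same description holds for Nori motives, and for rational Voevodsky motives over any scheme of finite type over $\Z$ or over a field. The main step is the vanishing of obstruction classes carried by the odd $K$-groups of $\Z$. With coefficients in $\F_\ell$ the analogous statement fails for every prime $\ell$.
\end{abstract}

\maketitle

\section{Introduction and Main Results}
Let $G$ be a split connected reductive group with maximal torus $T$, loop group $G_\cK$, jet group $G_\cO$, and affine Grassmannian $\Gr_G=G_\cK/G_\cO$. Adding loop rotations, we obtain the groups
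\[
    \bH:=G_\cO\rtimes\gm\subset\bL:=G_\cK\rtimes\gm.
\]
The $\bH$-orbits $j_\lambda\colon\Gr^\lambda\to\Gr_G$ are indexed by dominant cocharacters. We put $d_\lambda:=\dim\Gr^\lambda$. Let $\check G$ be the split Langlands dual group over $\Q$ and let $\dg$ be its Lie algebra.

\subsection{Recollection on Satake equivalences}
The geometric Satake equivalence~\cite{Gi,MV} identifies equivariant perverse sheaves on $\Gr_G$ with $\Rep\check G$. Two kinds of refinement concern us.

The first enriches the sheaves. Fedorov~\cite{Fe} proved that the category of equivariant pure Hodge modules on $\Gr_G$ is a twisted tensor product of $\Rep\check G$ with the category of pure Hodge structures, and he sketched the mixed case. Mixed Tate motives were treated by Richarz and Scholbach~\cite{RS2} and, integrally, by Cass, van den Hove and Scholbach~\cite{CHS1}. Perverse Nori motives were treated by Pham~\cite{Ph}. All these theorems describe abelian categories.

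The second, due to Bezrukavnikov and Finkelberg~\cite{BF}, describes the whole equivariant derived category of constructible sheaves. Its proof deduces formality from purity. That argument adapts to graded sheaf theories~\cite{SVW,ES,HL}, in which there are no extensions between Tate objects.

We prove a common refinement, for sheaf theories in which these extensions are present. In such theories purity does not in general imply formality~\cite{CCM,Ma}, so a different argument is needed.

\subsection{The dual side}\label{sect:dual}
Let $\check G_1:=\check G\times^{\mu_2}\gm$ be Deligne's modified dual group, where $\mu_2$ maps to $\check G$ by $2\rho$. A representation of $\check G_1$ has \emph{weight} $w$ if the central $\gm$ acts by $z^w$. Let $V_\lambda$ be the irreducible representation of $\check G$ with highest weight $\lambda$, placed in weight $d_\lambda$. Let $\Q(n)$ be the trivial representation of $\check G$, placed in weight $-2n$. The objects $\Q(n)$ generate the symmetric monoidal category $\cV:=\Perf(pt/\gm)$, where $\gm=\check G_1/\check G$.

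Let $U_\hbar$ be generated by $\dg$ and a central element $\hbar$, with relations $xy-yx=\hbar[x,y]$. We view it as a $\check G_1$-equivariant dg algebra with zero differential, whose generators have cohomological degree $2$ and weight $2$. An equivariant left $U_\hbar$-module is a bimodule: $xv-vx$ is $\hbar$ times the infinitesimal action of $x\in\dg$ on $v$. Let $\HC_\hbar$ be the thick subcategory of equivariant dg modules generated by the modules $U_\hbar\otimes V$ with $V\in\Rep\check G_1$. It is a $\cV$-linear monoidal category under $\otimes_{U_\hbar}$. Setting $\hbar=0$ gives
\[
    \HC_0=\Perf^{\check G_1}\bigl(\Sym(\dg(-1)[-2])\bigr).
\]

\subsection{Derived Satake equivalence for mixed Hodge modules}
Let $D^b_\bH\MHM(\Gr_G)$ and $D^b_{G_\cO}\MHM(\Gr_G)$ be the bounded equivariant derived $\infty$-categories of mixed Hodge modules with finite-dimensional support~\cite{Tu2}. For a polarizable mixed Hodge structure $\cH$, let $\IC_\lambda(\cH)$ be the tensor product of $\cH$ with the intersection cohomology Hodge module of $\overline{\Gr^\lambda}$.

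\begin{theorem}\label{th:Hodge}
There are $D^b\MHM(pt)$-linear equivalences of monoidal $\infty$-categories
\begin{align*}
    D^b_\bH\MHM(\Gr_G)&\simeq\HC_\hbar\otimes_\cV D^b\MHM(pt),\\
    D^b_{G_\cO}\MHM(\Gr_G)&\simeq\HC_0\otimes_\cV D^b\MHM(pt).
\end{align*}
They take $\IC_\lambda(\cH)$ to the product of $\cH$ with the free module on $V_\lambda$.
\end{theorem}

In particular, in the $G_\cO$-equivariant category $\RHom(\IC_\lambda(\cH),\IC_\mu(\cH'))$ is
\begin{equation}\label{eq:Ext}
    \bigoplus_{k\ge0}\Hom_{\check G}(V_\lambda,\Sym^k\dg\otimes V_\mu)\otimes
    \RHom\Bigl(\cH,\cH'\bigl(\tfrac{d_\lambda-d_\mu}2-k\bigr)\Bigr)[-2k].
\end{equation}
The first factor vanishes unless $d_\lambda-d_\mu$ is even. Theorems~1--3 of~\cite{Fe} are recovered from the terms with $k=0$; see Section~\ref{sect:ProofHodge}.

\subsection{Derived Satake equivalence for motives}
Theorem~\ref{th:Hodge} is a case of a statement about an arbitrary \emph{sheaf theory} $\D$ over a base $S$ (Definition~\ref{def:theory}). Examples are rational Voevodsky motives, Nori motives, mixed Hodge modules, and $\Q_\ell$-sheaves. Let $\D_c(S)$ be the category of compact objects on $S$. Let $\Sph^\rot_\D$ and $\Sph_\D$ be the categories of constructible $\bH$-equivariant and $G_\cO$-equivariant objects on $\Gr_G\times S$ (Definition~\ref{def:Sph}).

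\begin{theorem}\label{th:Motives}
For every sheaf theory $\D$ there are $\D_c(S)$-linear equivalences of monoidal $\infty$-categories
\[
    \Sph^\rot_\D\simeq\HC_\hbar\otimes_\cV\D_c(S),\qquad\Sph_\D\simeq\HC_0\otimes_\cV\D_c(S).
\]
All of them are induced by one equivalence over $\Spec\Z$. Hence they commute with base change and with realization functors.
\end{theorem}

The role of the fiber functor is now played by equivariant cohomology. Let $\D_c(pt/\bH)$ be the thick subcategory of $\D(pt/\bH)$ generated by pullbacks of objects of $\D_c(S)$. The category $\Sph^\rot_\D$ acts on it by Hecke correspondences, and $\cF\cdot\one$ is the equivariant cohomology of $\cF$. On the dual side put $Z_\hbar:=U_\hbar^{\check G}$. The category $\HC_\hbar$ acts on $\Perf(Z_\hbar)$ through a $\Q$-form $\kappa$ of the Kostant--Whittaker reduction (Section~\ref{sect:BF}).

\begin{theorem}\label{th:Fiber}
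The first equivalence of Theorem~\ref{th:Motives} extends to an equivalence of module categories $\D_c(pt/\bH)\simeq\Perf(Z_\hbar)\otimes_\cV\D_c(S)$ taking $\one$ to $Z_\hbar$. In particular, equivariant cohomology corresponds to $\kappa\otimes\Id$.
\end{theorem}

\subsection{Torsion coefficients}
Rational coefficients are essential in Theorem~\ref{th:Motives}, even if finitely many primes are excluded.

\begin{theorem}\label{th:Torsion}
Let $\ell$ be any prime, let $q\equiv1\pmod\ell$ be a prime, and let $G=\gm$. Let $\D$ be the theory of \'etale $\F_\ell$-sheaves over $S=\Spec\F_q$, and form $\HC_0$ and $\cV$ over $\F_\ell$. Then there is no $\D_c(S)$-linear monoidal equivalence $\Sph_\D\simeq\HC_0\otimes_\cV\D_c(S)$.
\end{theorem}

\subsection{The idea of the proof}
The Tate part of the motivic Satake category over $\Z$ is a deformation of $\HC_\hbar$ over the motivic cohomology of $\Z$. By Borel's theorem this is a first-order deformation, with one parameter for each odd $n\ge3$; these parameters correspond to the values $\zeta(n)$. We bound the group containing the class of the deformation by three spaces of invariant tensors on $\dg$. The Gelfand anti-involution of the loop group excludes two of them. The Chevalley involution excludes the third because $n$ is odd.

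\subsection{Future directions}
Two questions remain open here. First, the equivalence over $\Z$ depends on a choice of trivialization of the above deformation, and we do not single one out. Second, we prove compatibility with the commutativity constraint coming from fusion only on abelian categories. It would be interesting to have a Hodge or motivic version of the factorizable equivalence that Campbell and Raskin~\cite{CR} proved for $D$-modules.

\subsection{Notation and conventions}
Unless called additive or abelian, a category is a stable idempotent complete $\infty$-category, and tensor products of categories are idempotent completed. We write $pt$ for the base scheme, $\one$ for a unit object, and $\cF\{n\}:=\cF(n)[2n]$.

For objects $P,Q$ of a $\cV$-linear category, let $\uHom(P,Q)$ be the graded complex with components $\uHom(P,Q)_m:=\RHom(P,Q\{m\})$. We call $m$ the \emph{grade}. From now on the \emph{degree} of an element of a graded complex is its cohomological degree inside its component. Since even shifts produce no signs, $\uHom(\one,-)$ identifies $\operatorname{Ind}\cV$ with graded complexes as a symmetric monoidal category. In these terms the generators of $U_\hbar$ have grade $1$ and degree $0$. For a commutative algebra $k$ in graded complexes, ``$k$-linear'' and $\otimes_k$ refer to the category $\Perf(k)$ generated by the modules $k\{n\}$.

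\subsection{Organization of the paper}
Section~\ref{sect:sheaves} reduces everything to one category $\cC$ over $\Z$. Section~\ref{sect:graded} identifies its graded reduction and two symmetries. Section~\ref{sect:obstruction} proves that $\cC$ is a trivial deformation. Theorems~\ref{th:Hodge}--\ref{th:Fiber} are deduced in Section~\ref{sect:proofs}, and Theorem~\ref{th:Torsion} is proved in Section~\ref{sect:torsion}.

\section{Sheaves on the affine Grassmannian}\label{sect:sheaves}

\subsection{Sheaf theories and convolution}
Let $\DM$ denote motives with rational coefficients~\cite{CD}.

\begin{definition}\label{def:theory}
Let $S$ be a noetherian finite-dimensional scheme. A \emph{sheaf theory} over $S$ is a presentable coefficient system $\D$ on $S$-schemes of finite type~\cite{DG} satisfying \'etale descent, with a morphism of coefficient systems $r\colon\DM\to\D$. We require that $\D(S)$ be compactly generated, that its compact objects form a monoidal subcategory $\D_c(S)$, and that for $K,L\in\D_c(S)$
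\begin{equation}\label{eq:finite}
    \Hom(K,L\{-n\})=0\quad\text{for }n\gg0.
\end{equation}
\end{definition}

The functor $r$ commutes with $\otimes$, $f^*$, $f_!$, and, for smooth $f$, with the left adjoint of $f^*$. We also write $r$ for its composition with base change from $\Z$ to $S$.

Condition~\eqref{eq:finite} holds if $\D_c(S)$ has a bounded $t$-structure for which the Tate twist is exact. Thus the ind-completed derived categories of constructible sheaves and of mixed Hodge modules over $\C$, of perverse Nori motives over a subfield of $\C$, and of $\Q_\ell$-sheaves over a scheme of finite type over $\Z[1/\ell]$ are sheaf theories. For the Hodge and Nori cases see~\cite{Tu1,Tu2}.

If $S$ is of finite type over $\Z$ or over a field, then $\DM$ itself is a sheaf theory. Indeed, by~\cite[Sect.~4.4]{CD} it suffices to check~\eqref{eq:finite} when, up to twists and shifts, $K$ is the motive of a smooth $S$-scheme and $L=f_*\one$ with $f$ projective and with regular source. The group is then motivic cohomology of a regular scheme in negative weight, which is zero.

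We use the standard extension of $\D$ to ind-schemes and quotient stacks, and the standard construction of convolution; see~\cite{RS1,CHS2,HM}. Convolution $\star$ comes from the \v Cech nerve of the ind-proper morphism $pt/\bH\to pt/\bL$, whose first term is
\[
    \bH\backslash\Gr_G=(pt/\bH)\times_{pt/\bL}(pt/\bH).
\]
It is therefore linear over $\D(pt/\gm)$ and functorial in $\D$ and in automorphisms of $G$. Reversing the nerve gives a $\D(pt/\gm)$-linear anti-monoidal equivalence $\mathrm{inv}$, induced by inversion in $\bL$. Base change along $pt\to pt/\gm$ gives the version without rotation. The unit for convolution is denoted by $\delta$.

\begin{definition}\label{def:Sph}
The category $\Sph^\rot_\D$ is the thick subcategory of $\D(\bH\backslash\Gr_G)$ generated by the objects $j_{\lambda!}\one\otimes K$ with $K\in\D_c(S)$. The subcategory $\Sph_\D\subset\D(G_\cO\backslash\Gr_G)$ is defined in the same way.
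\end{definition}

Proposition~\ref{pr:basechange} will show that these are closed under convolution.

\subsection{Tate motives over $\Z$}
By Borel's theorem~\cite{Bo} (see also~\cite[Sect.~1]{DGo}), the group $H^i(\Z,\Q(n))$ is one-dimensional if $(i,n)=(0,0)$ or if $i=1$ and $n\ge3$ is odd. Otherwise it is zero. Hence the finite sums of the objects $\one(n)\in\DM(\Z)$ form an ordinary tensor category equivalent to $\Rep\gm$. This gives a symmetric monoidal functor $\cV\to\DM(\Z)$. Its image generates $\Perf(R)$, where $R:=\uHom(\one,\one)$.

Let $M$ be the graded complex with $M_n=\Q[2n-1]$ for odd $n\ge3$ and $M_n=0$ otherwise. For a graded complex $N$, let $B_N:=\Q\oplus N$ be the trivial square-zero extension.

\begin{lemma}\label{lm:R}
There is an isomorphism of commutative algebras $R\simeq B_M$.
\end{lemma}
\begin{proof}
The augmentation ideal of $R$ has cohomology $M$. Transfer its multiplication to a minimal $C_\infty$-structure on $M$. The grade $n$ part of $M^{\otimes k}$ lies in degree $k-2n$, and the $k$-ary operation has degree $2-k$. So this operation lands in degree $2-2n$, whereas $M_n$ lies in degree $1-2n$. All operations therefore vanish.
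\end{proof}

\subsection{Classifying stacks}
Let $H$ be an extension of a split connected reductive group by a split pro-unipotent group. Let $T_H$ be a split maximal torus and put $\Lambda_H:=X^*(T_H)\otimes\Q$. Unipotent radicals do not affect sheaves on a classifying stack. Replacing $T_H$ by a Borel subgroup, we may thus treat $p\colon pt/T_H\to pt/H$ as a flag variety bundle. An object of $\DM(pt/H)$ over $\Z$ is called \emph{even} if it is a finite sum of objects $\one\{n\}$.

\begin{lemma}\label{lm:BH}
(i) In any sheaf theory, for $K,L\in\D_c(S)$,
\[
    \RHom_{pt/T_H}(K,L)=\bigoplus_{n\ge0}\Sym^n\Lambda_H\otimes\RHom(K,L\{-n\}).
\]
(ii) The motive $p_*\one$ is even and has $\one$ as a direct summand.

\noindent(iii) If $p^*E$ is an iterated extension of objects $\one\{n\}$, then the motive $E$ is even.
\end{lemma}
\begin{proof}
(i) Since $pt/\gm$ is motivically equivalent to $\mathbb P^\infty$, the projective bundle formula gives the corresponding product. The product equals the sum by~\eqref{eq:finite}.

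(ii) Choose homogeneous polynomials, including $1$, that lift a basis of the coinvariant algebra. They define a morphism from an even object to $p_*\one$. Its invertibility can be checked on $\Spec\Z$. There both sides are even, by the Bruhat decomposition. A morphism of even objects on $\Spec\Z$ is invertible if its Betti realization is, and this is the case here.

(iii) On $pt/T_H$ we have $\uHom(\one,\one)=R\otimes\Sym\Lambda_H$, which has no cohomology in degree $1$. So $p^*E$ is even. By (ii), $E$ is a retract of the even object $p_*p^*E$. Such retracts correspond to finitely generated graded projective modules over $H^0\uHom_{pt/H}(\one,\one)\subset\Sym\Lambda_H$. This graded ring is connected, so these modules are free.
\end{proof}

In particular, the objects $\one\{n\}$ generate the monoidal subcategory $\Perf(R[\hbar])$ of $\DM(pt/\gm)$, where $\hbar$ is the first Chern class. Since $R_1=0$, the homomorphism $R[\hbar]\to R$ given by restriction to $pt$ is the base change of $\Q[\hbar]\to\Q$.

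\subsection{Bott--Samelson motives}
We work over $\Z$ and follow the usual pattern for parity sheaves~\cite{JMW,SVW}. Let $I\subset\bH$ be the standard Iwahori subgroup; all parahoric subgroups include the rotations. For a standard parahoric $J$, the projection $\pi_J\colon\bL/I\to\bL/J$ is smooth and projective. Call the following functors between the categories $\DM(\bH\backslash\bL/J)$ \emph{elementary}: the functors $\pi_J^*$ and $\pi_{J*}$, the twists $\{n\}$, and right translation on $\bL/I$ by a length zero element $\omega$ of the extended affine Weyl group.

A \emph{Bott--Samelson motive} is an object $\Pi(\delta)$, where $\Pi$ is a composition of elementary functors beginning and ending on $\Gr_G$. Apart from twists of $\delta$, these are the twists of the direct images of $\one$ under the multiplication maps
\begin{equation}\label{eq:BS}
    I\backslash J_1\times^I\dots\times^IJ_k/I\to\bH\backslash\Gr_G,
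\end{equation}
where each $J_i$ is a standard parahoric or a coset $I\omega$. Let $\cW$ be the additive $\infty$-category of retracts of finite sums of Bott--Samelson motives. Let $\cC$ be the thick subcategory of $\DM(\bH\backslash\Gr_G)$ that it generates.

\begin{lemma}\label{lm:BS}
(i) The category $\cW$ is stable under convolution, $\mathrm{inv}$, and pinned automorphisms of $G$.

\noindent(ii) For $P\in\cW$ the motives $j_\lambda^*P$ are even.

\noindent(iii) The category $\cC$ is generated by the objects $j_{\lambda!}\one\{n\}$.
\end{lemma}
\begin{proof}
(i) Base change and the projection formula give $\cF\star\Pi(\delta)=\Pi(\cF)$. The other two claims are visible from~\eqref{eq:BS}.

(ii) The stack $\bH\backslash\Gr^\lambda$ is $pt/H$ for a group $H$ as in Lemma~\ref{lm:BH}, with $T_H=T\times\gm$. The elementary functors commute with restriction of equivariance to $I$. The map $\pi_J$ sends each $I$-orbit onto an $I$-orbit by an affine space bundle, and the preimage of an orbit is a finite union of orbits. Hence these functors preserve the class of iterated extensions of objects $j_!\one\{n\}$, where $j$ runs over embeddings of $I$-orbits. This class contains $\delta$. Restricting to the point $t^\lambda$, we can apply Lemma~\ref{lm:BH}(iii). The proof of that lemma also shows that retracts of even objects are even.

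(iii) One inclusion follows from (ii). A reduced expression for the longest element of the double coset of $t^\lambda$ gives a Bott--Samelson motive $P$ supported on $\overline{\Gr^\lambda}$ with $j_\lambda^*P\ne0$. Now use (ii) and induction on $d_\lambda$.
\end{proof}

Thus $\cC$ is an $R[\hbar]$-linear monoidal category.

\begin{proposition}\label{pr:basechange}
(i) For $P,Q\in\cW$, the $R$-module $\uHom(P,Q)$ is a retract of a finite sum of modules $(R\otimes\Sym\Lambda_\bH)\{n\}$. Betti realization is fully faithful on the homotopy category of $\cW$.

\noindent(ii) For every sheaf theory, $r$ induces monoidal equivalences
\[
    \cC\otimes_R\D_c(S)\simeq\Sph^\rot_\D,\qquad(\cC\otimes_{\Q[\hbar]}\Q)\otimes_R\D_c(S)\simeq\Sph_\D.
\]
\end{proposition}
\begin{proof}
Full faithfulness of the first functor in (ii) means that for Bott--Samelson motives $P,Q$ and for $K,L\in\D_c(S)$ the map
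\[
    \RHom(K,\uHom(P,Q)\otimes_RL)\to\RHom(rP\otimes K,rQ\otimes L)
\]
is invertible. We simplify $P$ and $Q$ in three steps. Each step commutes with $r$, with tensoring by $K$ and $L$, and with forgetting the rotation.

First, every elementary functor has a left adjoint that is a composition of elementary functors, because $\pi_J$ is smooth and proper. So we may assume $Q=\delta$. Second, by adjunction and Lemma~\ref{lm:BS}(ii), we may replace $(P,\delta)$ by the pair $(\one\{n\},\one)$ on $pt/\bH$. Third, $\one$ is a retract of $p_*\one$, so it suffices to treat the same pair on $pt/T_\bH$.

For this pair Lemma~\ref{lm:BH}(i) gives the required isomorphism and both claims of (i). It also gives full faithfulness of the second functor in (ii), since $\Sym\Lambda_\bH=(\Sym\Lambda_T)[\hbar]$. The essential images are determined by Lemma~\ref{lm:BS}(iii).
\end{proof}

\section{The graded Satake category and its symmetries}\label{sect:graded}

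\subsection{The graded category}\label{sect:BF}
Put $\cC_0:=\cC\otimes_R\Q$ and let $\cA$ be the homotopy category of $\cW$. By Proposition~\ref{pr:basechange}(i), Lemma~\ref{lm:BS}, and the decomposition theorem, $\cA$ is the category of finite sums of the equivariant constructible complexes $\IC_\lambda[2n-d_\lambda]$, $n\in\Z$, on $\Gr_G(\C)$.

Suppose a category is generated by an additive subcategory whose mapping complexes are concentrated in degree zero. Then it is the bounded homotopy category of that subcategory, and this identification respects functors, monoidal structures, and module structures that preserve the subcategory (cf.~\cite{Ao}). By Proposition~\ref{pr:basechange}(i),
\[
    \uHom(P,Q)\otimes_R\Q=H^0\uHom(P,Q)\qquad(P,Q\in\cW).
\]
Hence $\cC_0=K^b(\cA)$ as a $\Q[\hbar]$-linear monoidal category. In the same way $\HC_\hbar=K^b(\cA')$, where $\cA'$ consists of the finite sums of modules $U_\hbar\otimes V[-w]$ with $V$ of weight $w$.

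Both $\cA$ and $\cA'$ receive essentially surjective monoidal functors from $\Rep\check G_1$. They send $V$ of weight $w$ to the shift by $[-w]$ of its Satake sheaf and of its free module, respectively. We denote both images by $V$.

We use the following result of Bezrukavnikov and Finkelberg~\cite[Thms.~2, 4, 5 and their proofs]{BF}.
\begin{quote}
There is a $\C[\hbar]$-linear monoidal equivalence $\cA'\otimes\C\simeq\cA\otimes\C$ compatible with the functors from $\Rep\check G_1$. It identifies equivariant cohomology with Kostant--Whittaker reduction, as monoidal functors to graded $Z_\hbar$-bimodules. Modulo $\hbar$, the latter functor is restriction to the Kostant slice.
\end{quote}
In~\cite{BF} the group is semisimple. For a torus the statement is immediate, and it is compatible with products. The general case follows using the isogeny $G\to G_{\mathrm{ad}}\times G/[G,G]$, which on both sides gives the full subcategory on the representations of $\check G_1$.

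Give $\dg$ weight zero and let $u\colon\dg\to\one\{1\}$ be the tautological morphism of $\cA'$. Under composition and tensor product, $\cA'$ is generated by $\Rep\check G_1$, $\hbar$, and $u$. By the definition of the bimodule structure, for every $V$
\begin{equation}\label{eq:moment}
    u\otimes\Id_V-(\Id_V\otimes u)\circ\mathrm{flip}=\hbar\cdot\mathrm{act}_V\colon\ \dg\otimes V\to V\{1\}.
\end{equation}
Any morphism $\dg\to\one\{1\}$ has the form $u\circ\phi+\hbar\chi$, with $\phi\in\End_{\check G}(\dg)$ and $\chi\in(\dg^*)^{\check G}$. Substituting it for $u$ on the left of~\eqref{eq:moment} gives $\hbar\cdot\mathrm{act}_V\circ(\phi\otimes\Id_V)$. Therefore
\begin{equation}\label{eq:solutions}
    \text{the solutions of~\eqref{eq:moment} are exactly the morphisms }u+\hbar\chi.
\end{equation}

\begin{lemma}\label{lm:rational}
The equivalence of Bezrukavnikov and Finkelberg can be chosen to be defined over $\Q$. In particular, $\cC_0\simeq\HC_\hbar$ as $\Q[\hbar]$-linear monoidal categories.
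\end{lemma}
\begin{proof}
View~\eqref{eq:moment} as a system of inhomogeneous linear equations over $\Q$ for an element of $\Hom_\cA(\dg,\one\{1\})$. It has a complex solution, hence a rational one. By~\eqref{eq:solutions} this solution is the image of some $u+\hbar\chi$. Compose the equivalence with the monoidal automorphism induced by the automorphism $x\mapsto x+\hbar\chi(x)$ of $U_\hbar$; this is compatible with Kostant--Whittaker reduction. All generators of $\cA'$ now go to rational morphisms, so the equivalence is defined over $\Q$.
\end{proof}

We identify $\cC_0$ with $\HC_\hbar$. Equivariant cohomology with $\Q$-coefficients then defines the functor $\kappa$ of Theorem~\ref{th:Fiber}.

\subsection{Two symmetries}
Let $X:=\dg^*/\check G_1$, where linear functions on $\dg^*$ have weight $2$. We view $X$ as a stack over $pt/\gm$; its products and its tangent complex are taken relative to this base. The reduction of $\cA$ modulo $\hbar$ is the category of vector bundles $\cO_X\otimes V$. Thus we have a monoidal equivalence
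\[
    \bar\cC:=\cC_0\otimes_{\Q[\hbar]}\Q\simeq\Perf(X).
\]

Let $\theta$ be the pinned automorphism of $G$ that acts on cocharacters by $-w_0$. It induces an $R[\hbar]$-linear monoidal autoequivalence of $\cC$. The Gelfand anti-involution $\sigma:=\theta\circ\mathrm{inv}$ induces an $R[\hbar]$-linear anti-monoidal one. Both preserve $\cW$, and both act on $\cC_0$ and $\bar\cC$. The use of $\sigma$ in the geometric Satake equivalence goes back to~\cite{Gi} and~\cite[Sect.~5.3]{BD}.

\begin{lemma}\label{lm:symmetries}
After extending scalars to $\C$, the following hold.

\noindent(i) The monoidal functor $\theta$ on $\Perf(X)$ is induced by an automorphism $\alpha$ of $\check G$ that acts by $-1$ on a Cartan subalgebra $\dt$.

\noindent(ii) The functor $\sigma$ on $\Perf(X)$, made monoidal by means of the symmetry of the tensor product, is pullback along $-1\colon\dg^*\to\dg^*$.
\end{lemma}
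\begin{proof}
Both $\theta$ and $\mathrm{inv}$ preserve perverse sheaves. They extend to the Hecke stacks over powers of a curve, so they respect the commutativity constraint defined by fusion (cf.~\cite[Sect.~VI.12]{FS}). Hence $\theta$ and $\sigma$ induce symmetric monoidal autoequivalences of $\Rep\check G_1$ that preserve weights and Tate twists. Over $\C$ these come from automorphisms of $\check G$.

Both $\theta$ and $\mathrm{inv}$ send $\IC_\lambda$ to $\IC_{-w_0\lambda}$. An automorphism of $\check G$ is determined up to inner automorphisms by its action on irreducible representations. So we may take the automorphism $\alpha$ for $\theta$ and the identity for $\sigma$.

It remains to find the images of $u$. The functor $\theta$, composed with the inverse of the autoequivalence of $\cA'$ induced by $\alpha$, takes $u$ to a solution of~\eqref{eq:moment}. By~\eqref{eq:solutions} it fixes $u$ modulo $\hbar$. The functor $\sigma$ interchanges the two terms on the left of~\eqref{eq:moment} and fixes the right side. So $-\sigma(u)$ is a solution, and $\sigma(u)=-u$ modulo $\hbar$.
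\end{proof}

\section{Vanishing of the obstruction}\label{sect:obstruction}
The goal of this section is the following statement.

\begin{proposition}\label{pr:formality}
There is an $R[\hbar]$-linear monoidal equivalence $\cC\simeq\cC_0\otimes R$ that reduces to the identity of $\cC_0$.
\end{proposition}

We identify $R$ with $B_M$. Products over $n$ run over odd $n\ge3$.

\subsection{The deformation complex}\label{sect:Z}
For a $k$-linear monoidal category $\cE$, let $\fZ(\cE)$ be the graded endomorphism algebra of the identity functor of $\cE$, viewed as a $k$-linear functor of $\cE$-bimodules. Equivalently, it is the endomorphism algebra of the unit of the Drinfeld center. Put $\fZ:=\fZ(\cC_0)$ with $k=\Q[\hbar]$, and $\bar\fZ:=\fZ(\bar\cC)$ with $k=\Q$. A monoidal or anti-monoidal autoequivalence $\gamma$ acts on these by transport of structure; we denote the action by $\gamma_*$.

The bar resolution presents $\fZ$ as a limit of graded complexes $\uHom(P,Q)$ with $P,Q\in\cC_0$. For a commutative $\Q[\hbar]$-algebra $k$, it presents $\fZ(\cC_0\otimes_{\Q[\hbar]}k)$ as the corresponding limit of the complexes $\uHom(P,Q)\otimes_{\Q[\hbar]}k$. Each $\uHom(P,Q)$ vanishes in sufficiently negative grades. Consequently we have exact triangles and a completeness property,
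\begin{equation}\label{eq:triangle}
    \fZ_{m-1}\xrightarrow{\hbar}\fZ_m\to\bar\fZ_m,\qquad\varprojlim_j\fZ_{m-j}=0,
\end{equation}
and, for any shift $N$ of $M$,
\begin{equation}\label{eq:ZN}
    \fZ(\cC_0\otimes B_N)_0=\fZ_0\oplus\prod_n\fZ_{-n}\otimes N_n.
\end{equation}
The second summand is a square-zero ideal. The same presentation shows that $\bar\fZ$ is naturally a retract of its analogue over $\C$.

\subsection{The obstruction class}
The relation between deformations and centers is well known~\cite{Fr,Ch}. We need a graded form of it that keeps track of anti-automorphisms, so we give a proof. The method of repeated looping is that of Lurie~\cite[Sect.~5]{Lu}.

\begin{lemma}\label{lm:ob}
There is a class $o\in\prod_nH^{2n+2}(\fZ_{-n})$ with the following properties.

\noindent(i) If $o=0$, then Proposition~\ref{pr:formality} holds.

\noindent(ii) We have $\theta_*o=o$ and $\sigma_*o=-o$.
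\end{lemma}
\begin{proof}
\emph{Step 1: looping.} Let $\Def(N)$ be the space of $B_N[\hbar]$-linear monoidal categories $\cE$ equipped with an equivalence $\cE\otimes_{B_N}\Q\simeq\cC_0$. It is pointed by $\cC_0\otimes B_N$, and $\Def(0)$ is contractible. Put $\Aut(N):=\Omega\Def(N)$. Since $B_N=\Q\times_{B_{N[1]}}\Q$, there is a natural map $\Def(N)\to\Aut(N[1])$. For $\cE\in\Def(N)$ the monoidal functor
\begin{equation}\label{eq:glue}
    \cE\to(\cE\otimes_{B_N}\Q)\times_{\cE\otimes_{B_N}B_{N[1]}}(\cE\otimes_{B_N}\Q)
\end{equation}
is fully faithful, because $\uHom(P,Q)\otimes_{B_N}-$ preserves cartesian squares. Its target depends only on the image of $\cE$ in $\Aut(N[1])$.

The space $\Aut(N)$ is a union of components of the space of $\Q[\hbar]$-linear monoidal sections of $\cC_0\otimes B_N\to\cC_0$. Applying full faithfulness of~\eqref{eq:glue} to $\cE=\cC_0\otimes B_N$, we see that $\Aut(N)\to\Omega\Aut(N[1])$ is an inclusion of components. We obtain maps
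\begin{equation}\label{eq:loops}
    \pi_0\Def(M)\to\pi_0\Aut(M[1])\hookrightarrow\pi_1\Aut(M[2])\hookrightarrow\pi_2\Aut(M[3]).
\end{equation}

\emph{Step 2: the last group.} Let $N=M[3]$ and $\cD=\cC_0\otimes B_N$. Let $\Bim$ be the space of $B_N[\hbar]$-linear $\cD$-bimodule categories whose reduction is identified with $\cC_0$. Let $\RMod$ be the analogous space of right modules. Both are pointed by $\cD$. A left $\cD$-action on the right module $\cD$ is the same as a monoidal functor $\cD\to\End_\cD(\cD)=\cD$. Hence the map
\[
    l\colon\Aut(N)\to\Bim,\qquad\phi\mapsto{}_\phi\cD,
\]
identifies $\Aut(N)$ with a union of components of the fiber of $\Bim\to\RMod$.

The space $\Omega^2\Bim$ consists of the automorphisms of the identity bimodule functor that reduce to $1$. By~\eqref{eq:ZN} it is the space underlying $\prod_n\fZ_{-n}\otimes N_n$. The group law on its components is addition, since $(1+z)(1+z')=1+z+z'$. Similarly, $\Omega^2\RMod$ is the space underlying $\prod_n\uHom(\one,\one)_{-n}\otimes N_n$. It is contractible, because $\uHom(\one,\one)=Z_\hbar$ has no negative grades. As $N_n=\Q[2n+2]$, we get an isomorphism
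\[
    l\colon\pi_2\Aut(M[3])\xrightarrow{\simeq}\pi_2\Bim=\prod_nH^{2n+2}(\fZ_{-n}).
\]
Let $\xi\in\pi_2\Aut(M[3])$ be the image of $\cC$ under~\eqref{eq:loops}, and put $o:=l(\xi)$.

\emph{Step 3: proof of (i).} If $o=0$, the image of $\cC$ in $\pi_0\Aut(M[1])$ is trivial. Then~\eqref{eq:glue} embeds both $\cC$ and $\cC_0\otimes R$ as full $R[\hbar]$-linear monoidal subcategories of
\[
    \cC_0\times_{\cC_0\otimes B_{M[1]}}\cC_0,
\]
compatibly with the first projection. Each of the two subcategories contains an object over every $P\in\cA$, and is generated by such objects.

An object of the fiber product is a triple $(P,P',\beta)$, where $\beta$ is an isomorphism $P\otimes B_{M[1]}\simeq P'\otimes B_{M[1]}$. The reduction of $\beta$ identifies $P'$ with $P$. If $P\in\cA$, then $\beta$ is determined up to homotopy by its reduction, because $\uHom(P,P)\otimes M[1]$ lies in negative degrees. So the object over $P$ is unique up to isomorphism, and the two subcategories coincide.

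\emph{Step 4: proof of (ii).} The functor $\theta$ acts on $\Def(N)$ by changing the identification with $\cC_0$. The functor $\sigma$ acts by also reversing the product of $\cE$. These actions are natural in $N$, so they commute with~\eqref{eq:loops}. They fix the class of $\cC$, since $\theta$ and $\sigma$ are defined on $\cC$. Thus both fix $\xi$. The map $l$ commutes with $\theta$, so $\theta_*o=o$.

For $\sigma$, consider the map
\[
    \Aut(N)\times\Aut(N)\to\Bim,\qquad(\phi,\psi)\mapsto{}_\phi\cD_\psi.
\]
Let $l$ and $l'$ be its restrictions to the two factors. Its restriction to the diagonal is null-homotopic, by the equivalences $\phi\colon\cD\simeq{}_\phi\cD_\phi$. So $l+l'=0$ on $\pi_2$. Since $\sigma$ interchanges left and right actions, $\sigma_*l(\xi)=l'(\sigma\xi)=-l(\xi)$.
\end{proof}

\subsection{The deformation complex modulo $\hbar$}
For $a,b,c\ge0$ put
\[
    E^{a,b,c}:=\bigl(\Sym^a\dg\otimes\textstyle\bigwedge^b\dg\otimes\Sym^c\dg^*\bigr)^{\check G}.
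\]

\begin{lemma}\label{lm:Zbar}
The group $H^i(\bar\fZ_m)$ has a finite filtration, stable under $\theta_*$ and $\sigma_*$, whose graded pieces are subquotients of the spaces $E^{a,b,c}$ with
\[
    b+2c=i,\qquad a-c=m.
\]
On the piece coming from $E^{a,b,c}$, the operator $\sigma_*$ acts by $(-1)^{a+b}$. On the piece coming from $E^{1,0,c}$, the operator $\theta_*$ acts by $(-1)^{c+1}$.
\end{lemma}
\begin{proof}
By~\cite[Thm.~1.2]{BFN}, the $\QCoh(X\times X)$-linear endofunctors of $\QCoh(X)$ form the category $\QCoh(LX)$, where $LX:=X\times_{X\times X}X$ is the derived fiber product. The identity functor corresponds to $e_*\cO_X$, where $e\colon X\to LX$ is the diagonal, a closed embedding. Therefore
\[
    \bar\fZ=\uHom_X(A,\cO_X),\qquad A:=e^*e_*\cO_X.
\]
Here $A$ is an augmented commutative $\cO_X$-algebra whose augmentation ideal lies in degrees $\le-1$. Its cotangent complex at the augmentation is
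\[
    L_{X/LX}=L_{X/X\times X}[1]=L_X[2].
\]
Filter $A$ by the derived powers of the augmentation ideal. The $p$-th step lies in degrees $\le-p$, and the $p$-th graded piece is $\Sym^p(L_X[2])$. We get a functorial finite filtration of $H^i(\bar\fZ_m)$, whose pieces are subquotients of $H^i(X,\Sym^p(T_X[-2])\{m\})$.

The complex $T_X[-2]$ is $\dg\otimes\cO\to\dg^*\otimes\cO$. The generators $\dg$ have degree $1$ and grade $0$, and the generators $\dg^*$ have degree $2$ and grade $-1$. The ring $\cO=\Sym\dg$ is generated in degree $0$ and grade $1$. Since $\check G$ is reductive, the cohomology of $\Sym^p(T_X[-2])$ is computed by a complex with terms $E^{a,b,c}$, $b+c=p$, placed in degree $b+2c$ and grade $a-c$. This gives the filtration. Its formation commutes with extension of scalars, so we may use Lemma~\ref{lm:symmetries}.

Reversing the tensor product of $\Perf(X)$ interchanges the factors of $X\times X$. This acts by $-1$ on the conormal complex of the diagonal, hence by $(-1)^{b+c}$ on the $p$-th piece. Pullback along $-1\colon\dg^*\to\dg^*$ acts on $E^{a,b,c}$ by $(-1)^{a+c}$. The product of these signs is $(-1)^{a+b}$.

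Finally, $E^{1,0,c}$ is the space of equivariant polynomial maps $f\colon\dg\to\dg$ of degree $c$, and $\theta_*$ conjugates $f$ by $d\alpha$. Such a map is determined by its restriction to $\dt$, and it maps $\dt$ to $\dt$. Since $d\alpha=-1$ on $\dt$, conjugation multiplies $f$ by $(-1)^{c+1}$.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:formality}}
In Lemma~\ref{lm:Zbar} we have $i+2m=2a+b$. Hence $\bar\fZ_m$ lies in degrees $\ge-2m$. By~\eqref{eq:triangle}, $\fZ_m$ is a limit of iterated extensions of the complexes $\bar\fZ_{m-j}$ with $j\ge0$. So it also lies in degrees $\ge-2m$.

Fix an odd $n\ge3$ and consider the exact sequence
\[
    H^{2n+2}(\fZ_{-n-1})\to H^{2n+2}(\fZ_{-n})\to H^{2n+2}(\bar\fZ_{-n}).
\]
The first group embeds into $H^{2n+2}(\bar\fZ_{-n-1})$, because $H^{2n+2}(\fZ_{-n-2})=0$. For that group $2a+b=0$, and for the last group $2a+b=2$. Thus $H^{2n+2}(\fZ_{-n})$ has a filtration, stable under $\theta_*$ and $\sigma_*$, with three graded pieces:
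\[
\begin{array}{c|c}
    \text{subquotient of}&\text{action}\\ \hline
    E^{0,0,n+1}&\sigma_*=1\\
    E^{0,2,n}&\sigma_*=1\\
    E^{1,0,n+1}&\theta_*=(-1)^{n+2}=-1
\end{array}
\]
Suppose the $n$-th component of $o$ is non-zero. Then its leading term is a non-zero vector $v$ in one of these pieces. By Lemma~\ref{lm:ob}(ii) it satisfies $\sigma_*v=-v$ and $\theta_*v=v$, which contradicts the table. So $o=0$, and Lemma~\ref{lm:ob}(i) applies. \qed

\section{Derived Satake equivalence for Hodge modules and motives}\label{sect:proofs}

\subsection{Proof of Theorem~\ref{th:Motives}}
Propositions~\ref{pr:basechange}(ii) and~\ref{pr:formality} and Lemma~\ref{lm:rational} give
\[
    \Sph^\rot_\D\simeq\cC\otimes_R\D_c(S)\simeq(\HC_\hbar\otimes R)\otimes_R\D_c(S)=\HC_\hbar\otimes_\cV\D_c(S).
\]
The equivalence $\cC\simeq\HC_\hbar\otimes R$ is $\Q[\hbar]$-linear. Setting $\hbar=0$ and using Proposition~\ref{pr:basechange}(ii) again, we get the statement for $\Sph_\D$. \qed

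\subsection{Proof of Theorem~\ref{th:Hodge}}\label{sect:ProofHodge}
Take $\D=\operatorname{Ind}D^b\MHM$ over $\C$. The stabilizers of points of $\Gr_G$ are connected, so an equivariant mixed Hodge module on an orbit is, up to a shift, pulled back from a point. By truncation and induction on the support, $\Sph^\rot_\D$ and $\Sph_\D$ are the entire bounded equivariant derived categories. Theorem~\ref{th:Motives} now gives the equivalences.

The module $U_\hbar\otimes V_\lambda[-d_\lambda]$ corresponds to a motive $P\in\cW$ with Betti realization $\IC_\lambda[-d_\lambda]$. By Lemma~\ref{lm:BS}(ii), $j_\lambda^*P=\one$. So the Hodge realization of $P[d_\lambda]$ is a mixed Hodge module with simple underlying perverse sheaf, and it extends the constant Hodge module on $\Gr^\lambda$. It is therefore $\IC_\lambda(\Q)$. The claim for general $\cH$ follows by linearity. \qed

\medskip
Let us recover the theorems of~\cite{Fe}. By~\eqref{eq:Ext}, only the terms with $k=0$ contribute to $\Hom$ and $\Ext^1$ between the objects $\IC_\lambda(\cH)$. So their finite sums are closed under extensions. They include all simple objects, so they exhaust $\MHM^{G_\cO}(\Gr_G)$. We obtain a monoidal equivalence of abelian categories
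\[
    \MHM^{G_\cO}(\Gr_G)\simeq\Rep\check G_1\boxtimes_{\Rep\gm}\MHM(pt),
\]
whose right side is the twisted product of~\cite{Fe}. It preserves weights. It lifts the usual Satake equivalence, and the functor to perverse sheaves is faithful, so it respects the commutativity constraints.

\subsection{Proof of Theorem~\ref{th:Fiber}}
Let $\cM\subset\DM(pt/\bH)$ be the thick subcategory generated by the even objects over $\Z$. For a Bott--Samelson motive $P$, the restriction of $P\cdot\one$ to $pt/I$ is an iterated extension of objects $\one\{n\}$, by the proof of Lemma~\ref{lm:BS}(ii). So $P\cdot\one$ is even, and $\cM$ is a $\cC$-module. The arguments of Proposition~\ref{pr:basechange} and Section~\ref{sect:BF} give
\[
    \cM\otimes_R\D_c(S)=\D_c(pt/\bH),\qquad\cM_0:=\cM\otimes_R\Q=\Perf(Z_\hbar),
\]
where $\cC_0$ acts on $\cM_0$ through $\kappa$. By Proposition~\ref{pr:formality}, $\cM$ is a deformation of the $\cC_0$-module $\cM_0$ over $R$. It suffices to show that this deformation is trivial. A trivialization matches $\one$ with $Z_\hbar\otimes R$, because lifts of this object are unique, as in Step~3 of Lemma~\ref{lm:ob}.

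Let $\fY$ be the graded endomorphism algebra of the identity functor of the $\cC_0$-module $\cM_0$. Let $\Def'(N)$ be the space of deformations of this module over $B_N$. Steps~1 and~3 of Lemma~\ref{lm:ob} apply to $\Def'$, with free $Z_\hbar$-modules in place of $\cA$. They show that $\cM$ is trivial if its class vanishes in
\[
    \pi_2\Def'(M[2])=\prod_nH^{2n+1}(\fY_{-n}).
\]
We claim that $\fY$ is zero in negative grades. As in Section~\ref{sect:Z}, it suffices to check this modulo $\hbar$ and over $\C$.

Then $\cM_0$ becomes the category of graded perfect complexes on the Kostant slice $\Sigma$, on which $\Perf(X)$ acts by restriction. The fiber product $\Sigma\times_{\dg^*/\check G}\Sigma$ is the universal centralizer $\mathcal J$, a smooth group scheme over $\Sigma$. By~\cite[Thm.~1.2]{BFN}, the algebra in question is $\RHom_{\mathcal J}(\cO_\Sigma,\cO_\Sigma)$. Its cohomology is the exterior algebra of the $\cO(\Sigma)$-module $\Lie\mathcal J$. By Kostant's theorems~\cite{Ko}, $\cO(\Sigma)=(\Sym\dg)^{\check G}$, and $\Lie\mathcal J$ is free on the differentials of the basic invariants. The differential of an invariant of polynomial degree $d$ has grade $d-1\ge0$. So all grades are non-negative, as claimed. \qed

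\section{Torsion coefficients}\label{sect:torsion}
We prove Theorem~\ref{th:Torsion}. A related non-formality of the integral motive of $\gm$ is noted in~\cite{CHS2}. Put $k:=\F_\ell$.

In each of the two categories, the endomorphisms of the unit over $\overline\F_q$ form an $E_2$-algebra with an action of Frobenius. A $\D_c(S)$-linear monoidal equivalence would identify these algebras with their actions. On the dual side the algebra is $\bigoplus_{n\ge0}k(-n)[-2n]$. Frobenius acts on it as the identity, because the Galois module $k(1)$ is trivial.

On the geometric side the algebra is the cochain algebra of $pt/\gm$, and geometric Frobenius is induced by the $q$-th power map of $\gm$. This map lifts to characteristic zero. So the algebra is $A:=C^*(Y,k)$ with $Y=K(\Z,2)$, and the automorphism is induced by multiplication by $q$ on $Y$. It suffices to show that this automorphism acts non-trivially on the cohomology of
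\[
    \fZ(\Perf A)=\RHom_{A\otimes_{A\otimes A}A}(A,A),
\]
since this complex depends functorially on the $E_2$-algebra $A$.

By the Eilenberg--Moore theorem, $A\otimes_{A\otimes A}A$ is the cochain algebra of the free loop space of $Y$. As $Y$ is an abelian group, this space is $Y\times\Omega Y=Y\times S^1$, compatibly with multiplication by $q$. Hence
\[
    \fZ(\Perf A)=\RHom_k(k\otimes_{C^*(S^1,k)}k,\,A).
\]
Modules over $C^*(S^1,k)$ are the locally unipotent complexes of representations of $\Z$. So $k\otimes_{C^*(S^1,k)}k$ is concentrated in degree zero and consists of the functions $\Z\to k$ on which translation acts unipotently. These are the locally constant functions on $\Z_\ell$. Thus $H^0\fZ(\Perf A)$ is the completed group algebra $k[[\Z_\ell]]$. Our automorphism acts on it through multiplication by $q^{\pm1}$ on $\Z_\ell$, which is not the identity. \qed

\end{document}
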